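\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\prob}{\mathbb P}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\ii}{\mathrm i}
\newcommand{\diff}{\mathrm d}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Large deviations for the product of conjugacy classes on the unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Draw two unitary matrices of size $n$ independently and uniformly in prescribed conjugacy classes. We prove that the spectral measure of their product satisfies a large deviation principle at speed $n^2$ whenever the two spectral measures converge, with no assumption on the limits. When the limits have finite logarithmic energy, the rate function is given by a concave variational problem on a triangle. The proof uses a translation invariant convex model of the product, in which the level condition of the fusion ring is a last passage percolation constraint. As a consequence, we obtain the exponential asymptotics in large rank of the volumes of moduli spaces of flat unitary connections on compact oriented surfaces with boundary, in the form of a large deviation principle for a boundary holonomy.
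\end{abstract}
\maketitle

\section{Introduction}

The product of two conjugacy classes of the unitary group $U_n$ is a random conjugacy class. Its possible values were described by Agnihotri and Woodward \cite{AW} and Belkale \cite{Bel}, and its typical value for large $n$ is the free multiplicative convolution of Voiculescu \cite{Voi}. Between these two results lies the question of how unlikely each of the other possible spectra is. The purpose of this paper is to answer it at the natural exponential scale $n^2$.

Large deviation principles at this speed are classical for a single invariant matrix \cite{BAG,HP}, whose eigenvalues have an explicit product density. For several matrices, the existence of the limit is already a difficulty, and it is closely tied to the convergence problem for microstates free entropy, see \cite{Jek}. For the sum of two invariant Hermitian matrices, Belinschi, Guionnet and Huang \cite{BGH} used spherical integrals to obtain an upper bound, together with a lower bound on a subset of spectra. Narayanan and Sheffield \cite{NS} then proved matching bounds under regularity assumptions on the two spectra, by means of the hives of Knutson and Tao \cite{KT}. We know of no corresponding result for products of unitary matrices.

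The multiplicative problem also has a geometric meaning. Up to explicit factors, the density of the product of two classes is the volume of a moduli space of flat connections on the three-holed sphere, and the volumes for other surfaces are obtained from it by gluing \cite{Wit}. Witten's series for these volumes oscillates, which makes it hard to use in large rank. Fran\c{c}ois and Tarrago \cite{FT} gave a positive formula for the three-holed sphere, mentioning the work \cite{NS} among their motivations, and it was extended to all surfaces in \cite{FGLT}. These formulas are sums of volumes of polytopes indexed by colored tilings, so that the convexity on which \cite{NS} relies is not available.

We follow another route, in two steps. We first write the law of the product by means of a single polytope of functions on a discrete triangle. All its inequalities are local and translation invariant, at the price of one auxiliary field which dominates a last passage percolation. The model has no special condition along the boundary, so a configuration can be restricted to a smaller triangle and smoothed. We then prove a variational principle for the volume of this polytope, in the spirit of \cite{CKP,NS}. The auxiliary field takes part in the patching arguments but carries no entropy.

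The first step owes much to earlier work. Fei \cite{Fei} recently proved that the fusion coefficients of $SL_n$ count the integer points of one polytope. It is cut out by tropicalized spinor coordinates, on the part of the half-spin cone where the coordinates of prefixes and suffixes do not vanish, and it is a projection of a polytope with $O(n^2)$ inequalities. Our polytope was suggested by this description, and we expect it to be the same one in another chart. We claim no novelty for the existence of such a polytope. What we need is a translation invariant presentation, for which we give a proof independent of \cite{Fei}, based on the cube recurrence of Henriques and Speyer \cite{HS}. Without the level condition one recovers, up to conventions, the skeps of Speyer \cite{Spe}. The idea of identifying a combinatorial rule through a Pieri identity is taken from \cite{KTW}, and the diagonalization of the Pieri operator at roots of unity is standard, see \cite{Rie}.

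\section{Notations and statement of the result}

Let $\mathcal M$ be the compact space of probability measures on the unit circle, with the quadratic Wasserstein distance $d$ associated with $|z-z'|$. Products of copies of $\mathcal M$ carry the maximum distance, and $\mathcal B(\cdot,\delta)$ denotes an open ball. The spectral measure of $X\in U_n$ is $\mu_X$, and
$$\Sigma(\mu)=\iint\log|z-z'|\,\diff\mu(z)\,\diff\mu(z')\in[-\infty,0].$$
We say that $\mu$ has finite energy if $\Sigma(\mu)>-\infty$. All large deviation principles are at speed $n^2$. On a compact metric space, laws $\prob_n$ satisfy such a principle with rate function $I$ if and only if, for every point $\xi$,
\begin{equation}\label{eq:local}
\lim_{\delta\to0}\liminf_{n\to\infty}\frac1{n^2}\log\prob_n(\mathcal B(\xi,\delta))=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{n^2}\log\prob_n(\mathcal B(\xi,\delta))=-I(\xi),
\end{equation}
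see \cite[Theorems 4.1.11 and 4.1.18]{DZ}.

\subsection*{The surface tension}
Let $e_1,e_2$ be the canonical basis of $\Z^2$, $e=e_1+e_2$ and $e'=e_1-e_2$. For $z=(i,j)$, write $(-1)^z=(-1)^{i+j}$, and call $z$ even if $(-1)^z=1$. Given two real functions $g,R$ on subsets of $\Z^2$, set
$$A(z)=g(z)-g(z-e_2),\qquad B(z)=g(z)-g(z-e_1),$$
and define seven linear forms $\Lambda_m=\Lambda_m(g,R)$ by
\begin{gather*}
\Lambda_1(z)=A(z)-A(z+e),\qquad \Lambda_2(z)=A(z)-A(z-e'),\\
\Lambda_3(z)=B(z)-B(z+e),\qquad \Lambda_4(z)=B(z)-B(z+e'),\qquad \Lambda_5(z)=R(z+e_2)-R(z),\\
\Lambda_6(z)=R(z+e_1)-R(z)+\Lambda_4(z),\qquad \Lambda_7(z)=R(z+e)-R(z)+\Lambda_3(z).
\end{gather*}
Each form at $z$ involves only sites at distance at most one from $z$ in the supremum norm, and the absolute values of its coefficients on $g$ sum to at most $4$. A vector $p=(p_m^s)_{1\le m\le7,\,s=\pm}\in\R^{14}$ is identified with the periodic field $p_m(z)=p_m^{(-1)^z}$. Inequalities involving vectors, and sums of a vector and a scalar, are understood entrywise.

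\begin{definition}[Surface tension]\label{def:sigma}
For an even integer $L\ge4$, let $Q_L=\{0,\dots,L-1\}^2$ and $Q_L^\circ=\{1,\dots,L-2\}^2$. For $p>0$, let $\mathcal Z_L(p)\subset\R^{Q_L^\circ}$ be the set of functions $f$ supported in $Q_L^\circ$ for which there is a function $q$ supported in $Q_L^\circ$ with $\Lambda(f,q)+p\ge0$ on $\Z^2$. With $Z_L(p)=\Vol\mathcal Z_L(p)$, the surface tension is
$$\sigma(p)=\lim_{L\to\infty}L^{-2}\log Z_L(p).$$
\end{definition}
Lemma \ref{lem:sigma} shows that the limit exists, is finite and is concave in $p$.

\subsection*{Profiles and their entropy}
Let $T=\{u\in\R^2,\ 0\le u_1\le u_2\le1\}$. A profile is a quadruple $\Phi=(G,\tilde G,F,\tilde F)$ of smooth functions on $T$. For $s=\pm$, set $a_s=\partial_2G+s\tilde G$ and $b_s=\partial_1G+s\tilde G$, and define $p_\Phi:T\to\R^{14}$ by
\begin{gather*}
p_1^s=-(\partial_1+\partial_2)a_s,\qquad p_2^s=(\partial_1-\partial_2)a_s,\qquad p_3^s=-(\partial_1+\partial_2)b_s,\qquad p_4^s=(\partial_2-\partial_1)b_s,\\
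p_5^s=\partial_2F-s\tilde F,\qquad p_6^s=\partial_1F-s\tilde F+p_4^s,\qquad p_7^s=(\partial_1+\partial_2)F+p_3^s.
\end{gather*}

\begin{definition}[Admissible profile]
A profile $\Phi$ is admissible if $p_\Phi>0$ and
\begin{equation}\label{eq:values}
\partial_2G-\partial_1G>0,\qquad F-\partial_1G-\partial_2G>0,\qquad 1+2\partial_1G-F>0
\end{equation}
on $T$. The boundary functions of a profile are defined for $t\in[0,1]$ by $\gamma_\Phi(t)=(\partial_1G+\partial_2G)(t,t)$ and
$$(\alpha_\Phi,\beta_\Phi)(t)=\begin{cases}(a_-,a_+)(0,2t)&\text{if }t\le1/2,\\ (b_-,b_+)(2t-1,1)&\text{if }t>1/2.\end{cases}$$
Its boundary $\partial\Phi\in\mathcal M^3$ consists of the images of the Lebesgue measure by $\exp(2\pi\ii\alpha_\Phi)$, $\exp(2\pi\ii\beta_\Phi)$ and $\exp(2\pi\ii\gamma_\Phi)$.
\end{definition}

\begin{definition}[Entropy]
For $\bmu\in\mathcal M^3$, set, with the convention $\sup\emptyset=-\infty$,
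$$S_\delta(\bmu)=\sup\Big\{\int_T\sigma(p_\Phi(u))\,\diff u,\ \Phi\text{ admissible},\ \partial\Phi\in\mathcal B(\bmu,\delta)\Big\},\qquad S(\bmu)=\lim_{\delta\to0}S_\delta(\bmu).$$
\end{definition}
Admissible profiles form a convex set, on which the integral is concave. We will see that it is bounded from above.

\subsection*{Statement of the results}
\begin{theorem}[Large deviations for the product of conjugacy classes]\label{thm:main}
Let $X_n,Y_n\in U_n$ be deterministic matrices such that $\mu_{X_n}\to\mu$ and $\mu_{Y_n}\to\nu$, and let $V_n$ be Haar distributed on $U_n$. Then the spectral measure of $X_nV_nY_nV_n^*$ satisfies a large deviation principle at speed $n^2$, with a rate function $I(\mu,\nu;\cdot)$ which depends only on $\mu$ and $\nu$. If $\mu$ and $\nu$ have finite energy, then
\begin{equation}\label{eq:rate}
I(\mu,\nu;\xi)=\frac34-\frac{\log2\pi}2+\frac{\Sigma(\mu)+\Sigma(\nu)-\Sigma(\xi)}2-S(\mu,\nu,\xi).
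\end{equation}
In general, $I(\mu,\nu;\xi)$ is the lower limit of $I(\mu',\nu';\xi')$ as $(\mu',\nu',\xi')\to(\mu,\nu,\xi)$ with $\mu',\nu'$ of finite energy.
\end{theorem}
The classes may be singular, and the measures $\mu,\nu$ may have atoms or be supported on the whole circle.

\subsubsection*{Volumes of moduli spaces of flat connections}
Fix integers $\mathsf g,\mathsf p\ge0$ with $\mathsf g+\mathsf p\ge1$, and deterministic matrices $X_{1,n},\dots,X_{\mathsf p,n}\in U_n$ whose spectral measures converge. Consider
$$W_n=\prod_{i=1}^{\mathsf g}V_iV_i'V_i^{-1}V_i'^{-1}\prod_{j=1}^{\mathsf p}V_j''X_{j,n}V_j''^{-1},$$
where all the matrices $V_i,V_i',V_j''$ are independent and Haar distributed. For regular classes and $2\mathsf g+\mathsf p\ge2$, the density of the class of $W_n^{-1}$ is, up to explicit factors, the volume of the moduli space of flat connections on a surface of genus $\mathsf g$ with $\mathsf p+1$ boundary components, see \cite{Wit,FGLT}.

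\begin{corollary}[Surfaces of arbitrary genus]\label{cor:surfaces}
The measure $\mu_{W_n}$ satisfies a large deviation principle at speed $n^2$. The rate function of one commutator is $\xi\mapsto\inf_\mu\{I(\mu,\bar\mu;\xi)-\Sigma(\mu)\}$, where $\bar\mu$ is the image of $\mu$ by complex conjugation. Multiplying two groups of factors with rate functions $H$ and $H'$ yields the rate function $\xi\mapsto\inf_{\mu,\nu}\{H(\mu)+H'(\nu)+I(\mu,\nu;\xi)\}$.
\end{corollary}
These statements concern volumes integrated over small neighborhoods of the last holonomy. We do not prove pointwise asymptotics of the density, and we do not compute $\sigma$ in closed form.

\subsubsection*{Sketch of the proof of Theorem \ref{thm:main} and Corollary \ref{cor:surfaces}}
Section \ref{sec:density} expresses the law of the product by means of a polytope of patterns. Section \ref{sec:tension} compares the volumes of cells with free and with fixed boundary. Section \ref{sec:convergence} deduces matching bounds on the volume of patterns, hence a joint principle for the spectra of two Haar matrices and of their product. A coupling argument then allows us to prescribe the first two spectra.

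\section{Density formula via the cube recurrence}\label{sec:density}

Let $n\ge3$ and $T_n=\{(i,j)\in\Z^2,\ 0\le i\le j\le n\}$. For $g:T_n\to\R$, the value $A(i,j)$ is defined for $0\le i<j\le n$ and $B(i,j)$ is defined for $1\le i\le j\le n$. The boundary $(\alpha,\beta,\gamma)\in(\R^n)^3$ of $g$ is given by
$$D_j=A(0,j),\quad D_{n+j}=B(j,n),\qquad \alpha_j=D_{2j-1},\quad\beta_j=D_{2j},\quad\gamma_j=g(j,j)-g(j-1,j-1).$$
Writing $|\theta|=\sum_j\theta_j$, we have $|\gamma|=|\alpha|+|\beta|$.

\begin{definition}[Pattern]
A pattern of level $k$ is a function $g:T_n\to\R$ with $g(0,0)=0$, for which there is a function $R$ on the domain of $B$ such that $\Lambda_1,\dots,\Lambda_7$ and
$$M_1(z)=A(z)-B(z),\quad M_2(z)=R(z)-g(z)+g(z-e),\quad M_3(z)=k+g(z+e_1)-g(z-e_1)-R(z)$$
are non-negative wherever they are defined.
\end{definition}

Patterns of a given level form a convex set. Let $\mathcal A_k=\{\theta\in\R^n,\ \theta_1\ge\dots\ge\theta_n\ge\theta_1-k\}$. For $\theta\in\mathcal A_1$, set $\Delta(\theta)=\prod_{i<j}2\sin\pi(\theta_i-\theta_j)$, and identify $\theta$ with the matrix $\operatorname{diag}(\exp(2\pi\ii\theta_j))$. Finally, let $N=n(n-1)/2$ and $c_n=(2\pi)^N\prod_{j<n}j!$. This section is devoted to the following result.

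\begin{theorem}[Law of the product]\label{thm:density}
The boundary of a pattern of level $k$ belongs to $\mathcal A_k^3$. Let $X,Y$ be independent and uniform in the classes of two interior points $\alpha,\beta$ of $\mathcal A_1$. Then the class of $XY$ is distributed as the class of $\gamma$ under the probability measure
$$\frac{c_n\,\Delta(\gamma)}{\Delta(\alpha)\Delta(\beta)}\prod_{1\le i\le j\le n-1}\diff g(i,j)$$
on the patterns of level $1$ whose first two boundary vectors are $\alpha$ and $\beta$.
\end{theorem}

\subsection{Solutions of the cube recurrence}
A function $x$ on the subsets of $[n]=\{1,\dots,n\}$ is called a solution if, for $a<b<c$ and $J$ disjoint from $\{a,b,c\}$,
\begin{equation}\label{eq:cube}
x(Jb)+x(Jac)=\max\{x(J)+x(Jabc),\ x(Ja)+x(Jbc),\ x(Jc)+x(Jab)\},
\end{equation}
where juxtaposition denotes union. The first assertion below is a special case of the results of \cite{HS}. We include a proof for completeness.

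\begin{lemma}[Interval coordinates]\label{lem:chart}
Arbitrary values on the intervals of $[n]$, including $\emptyset$, extend to a unique solution, which is integer-valued if these values are integers. Changing only the value on $\{1\}$ leaves $x(J)$ unchanged unless $J\cap\{1,2\}=\{1\}$.
\end{lemma}
\begin{proof}
If $J$ is not an interval, take $a=\min J$, $c=\max J$ and $b\notin J$ between them. Then \eqref{eq:cube} expresses $x(J)$ through sets which have a smaller diameter, or the same diameter and more elements. This gives uniqueness and integrality.

For existence, take a generic skew-symmetric matrix $(y_{ij})$ of size $n+1$ and a further variable $y_0$. Let $P_J$ be the Pfaffian indexed by $J$ or $J\cup\{n+1\}$, whichever has even size. The classical quadratic relation \cite{Knu} reads $P_{Jb}P_{Jac}+P_JP_{Jabc}=P_{Ja}P_{Jbc}+P_{Jc}P_{Jab}$. Hence $P'_J=y_0\,\ii^{|J|(|J|-1)/2}P_J$ satisfies
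$$P'_{Jb}P'_{Jac}=P'_JP'_{Jabc}+P'_{Ja}P'_{Jbc}+P'_{Jc}P'_{Jab}.$$
The values of $P'$ on intervals are algebraically independent: when they are ordered by length, each one involves a new variable, namely $y_0$, $y_{i,n+1}$ or $y_{ij}$. By the induction above, every $P'_J$ is a subtraction-free expression in these values. Tropicalizing gives a solution with arbitrary interval values.

Finally, the restriction of $x$ to the sets avoiding $1$ is a solution for $[n]\setminus\{1\}$, and its restriction to the sets containing $2$ is a solution for $[n]\setminus\{2\}$. In both cases, the interval values are taken on sets which are intervals containing $\{1,2\}$ or which avoid $1$. Applying uniqueness first to the former restriction and then to the latter proves the last assertion.
\end{proof}

From now on, solutions are considered up to the addition of functions $J\mapsto c_0+\sum_{i\in J}c_i$. Write $x(i,j)=x(\{i+1,\dots,j\})$. The numbers
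$$\kappa(i,j)=x(i-1,j)+x(i,j-1)-x(i,j)-x(i-1,j-1),\qquad1\le i<j\le n,$$
are free coordinates on solutions, and we call $x$ integral if they are integers. Fix $k$ and $D_1,\dots,D_{2n}$. We identify $x$ with the unique function $g$ on $T_n$ which vanishes at $(0,0)$, has boundary values $D$, and satisfies
$$\kappa(i,j)=A(i-1,j)-A(i,j)=B(i,j-1)-B(i,j).$$
For integer $D$, integral solutions correspond to integer-valued functions $g$.

Extend $D$ to $\Z$ by $D_{t+2n}=D_t-k$. Let $C_t=\{1,\dots,t\}$ and $C_{n+t}=[n]\setminus C_t$ for $0\le t\le n$, with indices in $\Z/2n\Z$. Let $C'_t$ be the symmetric difference of $C_t$ and $\{t,t+1\}$, these two letters being read modulo $n$. Define
\begin{align*}
h_t&=D_t-D_{t+1}+x(C_{t-1})+x(C_{t+1})-x(C_t)-x(C_t'),\\
\gamma_t&=D_t+D_{t+n}+x(C_{t-1})+x(C_{t+n-1})-x(C_t)-x(C_{t+n}).
\end{align*}
Then $h_{t+2n}=h_t$ and $\gamma_{t+n}=\gamma_t-k$. For $1\le t\le n$, telescoping gives $\gamma_t=D_t+D_{t+n}-\sum_{i<t}\kappa(i,t)+\sum_{j>t}\kappa(t,j)=A(t-1,t)+B(t,t)$, so that the notation agrees with the boundary of $g$.

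Define the last passage time $\rho$ on the domain of $B$ by $\rho(i,i)=D_1$, $\rho(1,j)=\rho(1,j-1)+\kappa(1,j)$ and
\begin{equation}\label{eq:lpp}
\rho(i,j)=\max\{\rho(i-1,j-1),\ \kappa(i,j)+\rho(i-1,j),\ \kappa(i,j)+\rho(i,j-1)\},\qquad2\le i<j.
\end{equation}

\begin{lemma}[Local form of the inequalities]\label{lem:local}
We have $h_n=M_1(1,n)$, $h_0=k+B(n,n)-\rho(n-1,n)$ and, for $1\le t<n$,
$$h_t=\min_{i}\{\Lambda_1(i,t),\Lambda_2(i,t)\},\qquad h_{n+t}=\min_j\{\Lambda_3(t,j),\Lambda_4(t,j)\},$$
where the minima run over the forms which are defined. The function $g$ is a pattern of level $k$ if and only if all $h_t$ are non-negative, and one can then take $R=\rho+B$.
\end{lemma}
\begin{proof}
Both $h_n$ and $M_1(1,n)$ equal $D_n-D_{n+1}-\kappa(1,n)$. Fix $1\le t<n$ and set, for $0\le i<t<j\le n$,
\begin{align*}
h^{(i)}&=A(i,t)-A(i,t+1)+x(i,t-1)+x(i,t+1)-x(i,t)-x(\{i+1,\dots,t-1\}\cup\{t+1\}),\\
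h^{[j]}&=B(t,j)-B(t+1,j)+x(t-1,j)+x(t+1,j)-x(t,j)-x(\{t\}\cup\{t+2,\dots,j\}).
\end{align*}
Then $h^{(0)}=h_t$, $h^{(t-1)}=\Lambda_1(t-1,t)$, $h^{[n]}=h_{n+t}$ and $h^{[t+1]}=\Lambda_3(t,t)$. Apply \eqref{eq:cube} to the letters $(i,t,t+1)$ with $J=\{i+1,\dots,t-1\}$, and to the letters $(t,t+1,j)$ with $J=\{t+2,\dots,j-1\}$. We get
$$h^{(i-1)}=\min\{\Lambda_2(i,t),\Lambda_1(i-1,t),h^{(i)}\},\qquad h^{[j]}=\min\{\Lambda_4(t,j),\Lambda_3(t,j-1),h^{[j-1]}\},$$
which proves the two formulas. Next, \eqref{eq:cube} for the letters $(1,i,j)$ with $J=\{i+1,\dots,j-1\}$ shows that
$$D_1+x(\{1\}\cup\{i+1,\dots,j\})-x(i,j)-x(\{1\})+x(\emptyset)$$
satisfies \eqref{eq:lpp}. It has the boundary values of $\rho$, so it equals $\rho(i,j)$. Taking $(i,j)=(n-1,n)$ gives $h_0$.

Write $R=\rho'+B$. The inequalities $\Lambda_5,\Lambda_6,\Lambda_7\ge0$ say that $\rho'$ is a supersolution of the recursion defining $\rho$. Moreover, $M_2(1,1)=\rho'(1,1)-D_1$ and $M_3(n-1,n)=k+B(n,n)-\rho'(n-1,n)$. For a pattern we thus have $\rho'\ge\rho$, and all $h_t$ are non-negative. Conversely, suppose that all $h_t$ are non-negative and take $\rho'=\rho$. Then all $\Lambda_m$ are non-negative, as are $M_1(1,n)$, $M_2(1,1)$ and $M_3(n-1,n)$. The identities
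\begin{align*}
M_1(z+e_1)-M_1(z)&=\Lambda_4(z),& M_1(z)-M_1(z+e_2)&=\Lambda_2(z),\\
M_2(z+e_2)-M_2(z)&=\Lambda_5(z)+\Lambda_1(z-e_1),& M_2(z+e)-M_2(z)&=\Lambda_7(z)+\Lambda_1(z-e_1),\\
M_3(z)-M_3(z+e_1)&=\Lambda_6(z)+\Lambda_3(z+e'),& M_3(z)-M_3(z+e)&=\Lambda_7(z)+\Lambda_3(z+e_1)
\end{align*}
propagate these three inequalities to all sites.
\end{proof}

In a pattern, $A$ and $B$ are non-increasing in the direction $e$, and $A\ge B$. Therefore
\begin{equation}\label{eq:bounded}
\min_{1\le t\le2n}D_t\le B(i,j)\le A(i,j)\le\max_{1\le t\le 2n}D_t,\qquad1\le i<j\le n.
\end{equation}
Patterns with given $\alpha,\beta$ thus form a bounded set, which is reduced to $g=0$ when $\alpha=\beta=0$.

\subsection{A Pieri identity}
We denote by $\delta_t$ the indicator of the class of $t$, taken modulo $2n$ when it is added to $D$ and modulo $n$ when it is added to $\alpha$, $\beta$ or $\gamma$. The operators below play the role of the Kashiwara operators of a crystal.

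\begin{lemma}[Raising operators]\label{lem:raising}
For $t\in\Z/2n\Z$, there are a bijection $E_t$ of the set of solutions, preserving integrality, and functions $\varphi_t,\psi_t,h_t^\circ$ with the following properties, $\varphi_t$ and $\psi_t$ being integers on integral solutions.
\begin{enumerate}
\item $E_t$ adds $1$ to $h_t$, adds $\delta_t-\delta_{t+1}$ to $\gamma$, and fixes $h_s$ for $s\notin\{t-1,t,t+1,t+n\}$.
\item $h_t+h_{t+1}=D_t-D_{t+2}-\max\{0,\varphi_t,\psi_t\}$. The operator $E_t$ lowers $\varphi_t$ by $1$ and fixes $\psi_t$, while $E_{t+1}$ lowers $\psi_t$ by $1$ and fixes $\varphi_t$.
\item $h_{t+n}=\min\{h_t^\circ,\ \gamma_t-\gamma_{t+1}-h_t\}$, and $E_t$ fixes $h_t^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varpi(J)$ be the symmetric difference of $J+1$, read modulo $n$, and $\{1\}$. Then $\varpi(C_t)=C_{t+1}$, $\varpi(C'_t)=C'_{t+1}$ and $\varpi^{2n}$ is the identity. The map $\varpi$ permutes the relations \eqref{eq:cube}. This is clear for $c<n$. For $c=n$, the new letters are $1<a+1<b+1$, and the traces $\{b\}$, $\{a,c\}$ on the left-hand side become $\{1,b+1\}$, $\{a+1\}$, as required. Hence replacing $x$ by $x\circ\varpi$ and $D_t$ by $D_{t+1}$ shifts the indices of $h$ and $\gamma$ by one.

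Let $E_1$ lower $x(\{1\})$ by $1$ and fix the other interval values, and define $E_t$ by conjugation with $\varpi^{t-1}$. By Lemma \ref{lem:chart}, $E_t$ lowers $x(C_t)$ by $1$ and only changes $x(J)$ when $J$ and $C_t$ have the same trace on $\{t,t+1\}$. It suffices to prove the lemma for $t=1$.

Among the sets $C_s$ and $C'_s$, those with trace $\{1\}$ on $\{1,2\}$ are $C_1,C'_0,C'_2$ and $C'_{n+1}$, which gives (1). Property (2) is \eqref{eq:cube} for the letters $(1,2,3)$ and $J=\emptyset$, with
$$\varphi_1=x(\{1\})+x(\{2,3\})-x(\emptyset)-x(C_3),\qquad\psi_1=x(\{1,2\})+x(\{3\})-x(\emptyset)-x(C_3).$$
Finally, $E_1$ only changes $\kappa(1,2)$, hence only the value $g(1,1)$. In the formula of Lemma \ref{lem:local} for $h_{n+1}$, this value only occurs in $\Lambda_3(1,1)=\gamma_1-\gamma_2-\Lambda_1(0,1)$. Since $h_1=\Lambda_1(0,1)$, this gives (3).
\end{proof}

If all $h_t$ are non-negative, (2) and (3) yield $D_t\ge D_{t+2}$ and $\gamma_t\ge\gamma_{t+1}$ for all $t\in\Z$. This proves the first assertion of Theorem \ref{thm:density}. For an integer $k\ge0$, let $N_k(\alpha,\beta,\gamma)$ be the number of integer-valued patterns of level $k$ with boundary $(\alpha,\beta,\gamma)$.

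\begin{proposition}[Pieri identity]\label{prop:pieri}
For $\alpha,\beta,\gamma\in\mathcal A_k\cap\Z^n$,
$$\sum_{c=1}^nN_k(\alpha+\delta_c,\beta,\gamma)+\sum_{c=1}^nN_k(\alpha,\beta+\delta_c,\gamma)=2\sum_{c=1}^nN_k(\alpha,\beta,\gamma-\delta_c).$$
\end{proposition}
\begin{proof}
Let $D$ be given by $\alpha,\beta$, and write $\gamma(x)$ for the third boundary vector of $x$. Call a state a pair $(t,x)$, with $t\in\Z/2n\Z$ and $x$ integral, such that
\begin{itemize}
\item $\gamma(x)=\gamma-\delta_t$, $h_t\ge-1$ and $h_s\ge0$ for $s\ne t$,
\item if $h_{t-1}=0$ and $h_t=-1$, then $\psi_{t-1}>\varphi_{t-1}$.
\end{itemize}
There are finitely many states, by \eqref{eq:bounded} applied to the sequence $D_t-t$ at level $k+2n$. The states with $h_{t-1}\ge1$ are the patterns with boundary $(D+\delta_t,\gamma)$, so they are counted by the left-hand side. The states with $h_t\ge0$ are counted by the right-hand side. It remains to show that $(t,x)\mapsto(t+1,y)$, $y=E_tx$, is a bijection between the complements of these two families, that is, from the states $(t,x)$ with $h_t(x)=-1$ to the states $(t+1,y)$ with $h_t(y)=0$.

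We use three consequences of Lemma \ref{lem:raising}(2).
\begin{enumerate}
\item[(a)] $E_t$ lowers $h_{t+1}$ by $0$ or $1$, and fixes it exactly when $\varphi_t>\max\{0,\psi_t\}$.
\item[(b)] $E_t$ lowers $h_{t-1}$ by $0$ or $1$, and fixes it exactly when $\psi_{t-1}>\max\{0,\varphi_{t-1}\}$.
\item[(c)] If $h_s+h_{s+1}=-1$, then $\max\{\varphi_s,\psi_s\}\ge1$, because $D_s\ge D_{s+2}$.
\end{enumerate}

Let $(t,x)$ be a state with $h_t(x)=-1$. Then $\gamma(y)=\gamma-\delta_{t+1}$, $h_t(y)=0$ and $h_{t+1}(y)\ge-1$. By Lemma \ref{lem:raising}(3), $h_{t+n}(y)\ge h_{t+n}(x)\ge0$. We also have $h_{t-1}(y)\ge0$: this follows from (b) if $h_{t-1}(x)\ge1$, and from (b), (c) and the second condition on states if $h_{t-1}(x)=0$. If $h_{t+1}(y)=-1$, then $h_{t+1}(x)=0$, so (a) and (c) give $\varphi_t(x)\le\psi_t(x)$, and thus $\varphi_t(y)<\psi_t(y)$. Hence $(t+1,y)$ is a state.

Conversely, let $(t+1,y)$ be a state with $h_t(y)=0$, and let $x=E_t^{-1}y$. Then $\gamma(x)=\gamma-\delta_t$, $h_t(x)=-1$ and $h_{t\pm1}(x)\ge h_{t\pm1}(y)$. If $h_{t+1}(y)=-1$, then $\varphi_t(y)<\psi_t(y)$, so $\varphi_t(x)\le\psi_t(x)$ and $h_{t+1}(x)=0$ by (a). Thus $h_{t\pm1}(x)\ge0$ in all cases. Next,
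$$h_{t+n}(x)=\min\{h_t^\circ(y),\ (\gamma_t-1-\gamma_{t+1})+1\}\ge0.$$
Finally, if $h_{t-1}(x)=0$, then $h_{t-1}(y)=0$ too, and (b) gives $\psi_{t-1}(x)>\varphi_{t-1}(x)$. Hence $(t,x)$ is a state.
\end{proof}

\subsection{Diagonalization and semi-classical limit}
For $y\in\mathbb C^n$ and $\lambda\in\Z^n$, let $a_y(\lambda)=\det(y_i^{\lambda_j+n-j})$. A single Pieri identity does not determine the fusion ring in general. It does when $n+k$ is a large prime, and this is enough for our purpose.

\begin{proposition}[Verlinde formula]\label{prop:verlinde}
Suppose that $K=n+k$ is a prime larger than $3n$, and let $y_1,\dots,y_n$ be distinct $K$-th roots of unity. For $\alpha,\beta\in\mathcal A_k\cap\Z^n$,
$$\sum_\gamma N_k(\alpha,\beta,\gamma)\,a_y(\gamma)=\frac{a_y(\alpha)a_y(\beta)}{a_y(0)}.$$
\end{proposition}
\begin{proof}
Adding $\lceil(i+j)/2\rceil$ to $g$ and $1$ to $R$ preserves patterns and adds $(1,\dots,1)$ to $\alpha$ and $\gamma$. The function $\lfloor(i+j)/2\rfloor$ does the same for $\beta$ and $\gamma$. Hence $N_k$ induces a function on $\mathcal P^3$, where $\mathcal P=(\mathcal A_k\cap\Z^n)/\Z(1,\dots,1)$: we choose representatives with $|\gamma|=|\alpha|+|\beta|$ if possible, and take the value zero otherwise. This function still satisfies Proposition \ref{prop:pieri}.

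Let $\Omega$ be the set of $n$-element sets $y\subset\mathbb C$ whose elements have product $1$ and equal $K$-th powers, each set being ordered arbitrarily. The functions $(a_y)_{y\in\Omega}$ form an orthogonal basis of $\mathbb C^{\mathcal P}$. This is the unitarity of the Kac--Peterson matrix \cite[Theorem 13.8]{Kac}. With $s(y)=\sum_iy_i$, we have
$$\sum_ca_y(\lambda+\delta_c)=s(y)a_y(\lambda),\qquad\sum_c\overline{a_y(\lambda-\delta_c)}=s(y)\overline{a_y(\lambda)}.$$
The terms whose argument leaves $\mathcal A_k$ vanish, since two columns are then proportional. By Proposition \ref{prop:pieri}, a function $a_y(\alpha)a_{y'}(\beta)\overline{a_{y''}(\gamma)}$ can occur in the expansion of $N_k$ only if $s(y)+s(y')=2s(y'')$.

As $K$ is prime to $n$, we can write $y=\omega Y$, where $\omega^n=1$ and $Y$ is a set of $K$-th roots of unity, and likewise for $y'$ and $y''$. The $K$-th cyclotomic polynomial is irreducible over $\mathbb Q(\exp(2\pi\ii/n))$. The relation above therefore forces $\omega\mathbf 1_Y+\omega'\mathbf 1_{Y'}-2\omega''\mathbf 1_{Y''}$ to be constant on the $K$-th roots of unity. The constant is zero because $K>3n$. Evaluating on $Y''$ gives $y=y'=y''$.

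By orthogonality, $\sum_\gamma N_k(\alpha,\beta,\gamma)a_y(\gamma)$ is thus a multiple of $a_y(\alpha)a_y(\beta)$, with a factor depending only on $y\in\Omega$. The only pattern with $\alpha=\beta=0$ is $g=0$, so the factor is $1/a_y(0)$. By homogeneity, the condition on the product of the $y_i$ can be dropped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $\chi$ be an irreducible character of $U_n$, with highest weight $\tau$ and dimension $\dim\chi$. We apply Proposition \ref{prop:verlinde} to $y_j=\exp(2\pi\ii(\tau_j+n-j)/K)$ and to weights $\alpha^{(k)},\beta^{(k)}$ with $\alpha^{(k)}/K\to\alpha$ and $\beta^{(k)}/K\to\beta$, as $K$ goes to infinity along primes. By Weyl's formulas, if $\lambda/K\to\theta$, then
$$a_y(\lambda)\to\ii^N\exp(\pi\ii(n-1)|\theta|)\,\Delta(\theta)\chi(\theta),\qquad\text{while}\qquad K^Na_y(0)\to\ii^Nc_n\dim\chi.$$
By Lemma \ref{lem:local}, patterns with given $\alpha,\beta$ are defined by finitely many affine inequalities on $\kappa\in\R^N$, each with a non-zero linear part. They form a bounded set by \eqref{eq:bounded}. After division by $K^N$, the sum in Proposition \ref{prop:verlinde} is thus a convergent Riemann sum. Using $|\gamma|=|\alpha|+|\beta|$, we obtain
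$$\int\chi(\gamma)\,\frac{c_n\Delta(\gamma)}{\Delta(\alpha)\Delta(\beta)}\,\diff g=\frac{\chi(\alpha)\chi(\beta)}{\dim\chi}=\mathbb E[\chi(XY)].$$
Characters determine measures on conjugacy classes, and the theorem follows.
\end{proof}

\section{Surface tension and boundary conditions}\label{sec:tension}

We now show that $\sigma$ is well defined, and that it also bounds the volume of a cell with free boundary. A cell is a set $Q_L+v$ with $v$ even, and its inner sites are those of $Q_L^\circ+v$.

\begin{lemma}[Patching]\label{lem:patch}
Let $O\subset\Z^2$ be a finite set containing disjoint cells $Q_L+v_r$. Let $N_1$ be their total number of inner sites and $N_2=\#O-N_1$. Let $w=(w_m(z))$ be a field such that $w\ge w_*>0$ on $\Z^2$ and $w\ge p_r>0$ on the $r$-th cell, with $p_r\in\R^{14}$. For $0<\varepsilon<1$, there is a subset of $\R^O$ of volume
$$(1-\varepsilon)^{N_1}(\varepsilon w_*/2)^{N_2}\prod_rZ_L(p_r)$$
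whose elements $f$ satisfy $|f|\le\varepsilon w_*/4$ outside the inner sites, and $\Lambda(f,q)+w\ge0$ on $\Z^2$ for some $q$ supported on the inner sites.
\end{lemma}
\begin{proof}
Take $f=(1-\varepsilon)\sum_rf_r+f'$ and $q=(1-\varepsilon)\sum_rq_r$. Here $(f_r,q_r)$ is a translate by $v_r$ of a pair as in the definition of $\mathcal Z_L(p_r)$, and $f'$ is any function on the $N_2$ remaining sites with $|f'|\le\varepsilon w_*/4$. The field $\Lambda(f_r,q_r)$ vanishes outside the $r$-th cell, and $|\Lambda(f',0)|\le\varepsilon w_*$. Hence $\Lambda(f,q)\ge-(1-\varepsilon)w-\varepsilon w_*\ge-w$.
\end{proof}

\begin{lemma}[Existence of the surface tension]\label{lem:sigma}
The limit in Definition \ref{def:sigma} exists, locally uniformly on $(0,\infty)^{14}$. The function $\sigma$ is finite, continuous, concave and non-decreasing, with $\sigma(tp)=\sigma(p)+\log t$ and $\sigma(p)\ge\log(\min p/2)$. For $\varepsilon>0$ and $L$ large enough,
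\begin{equation}\label{eq:uniform}
L^{-2}\log Z_L(p)\le\sigma(p)+\varepsilon/2\qquad\text{for all }p\ge\varepsilon.
\end{equation}
Moreover, the functions $f,q$ in Definition \ref{def:sigma} are bounded by $C_L\max p$, where $C_L$ depends only on $L$.
\end{lemma}
\begin{proof}
The set $\mathcal Z_L(p)$ contains the cube $|f|\le\min p/4$. In the other direction, consider the numbers $(\Lambda_1(f)+p_1)(z-e)$ for $z\in Q_L^\circ$. Each of them is $-f(z)$ plus a constant and a combination of values at sites with smaller $i+j$, so they are unimodular affine coordinates of $f$. They are non-negative, and their sum is at most $L^2\max p$, because $\Lambda_1(f)$ is supported in $Q_L$ and has sum zero. Thus $\mathcal Z_L(p)$ lies in a simplex, which bounds $f$ and gives $L^{-2}\log Z_L(p)\le\log\max p+O(1)$. The inequality $\Lambda_5+p_5\ge0$ gives $|q|\le L\max p$.

Apply Lemma \ref{lem:patch} with $O=Q_{L'}^\circ$ and $w=p$. For $0<w_*\le\min\{1,\min p\}$ and $0<\varepsilon'<1$, we get
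$$\liminf_{L'\to\infty}L'^{-2}\log Z_{L'}(p)\ge L^{-2}\log Z_L(p)+\log(1-\varepsilon')+\frac4L\log\frac{\varepsilon'w_*}2.$$
Taking the upper limit in $L$ and letting $\varepsilon'\to0$ shows that the limit exists. The same inequality with $w_*=\min\{1,\varepsilon\}$ gives \eqref{eq:uniform}.

The function $Z_L$ is non-decreasing, homogeneous of degree $(L-2)^2$, and log-concave by the Brunn--Minkowski inequality. The first two properties make the functions $L^{-2}\log Z_L$ equicontinuous, and the remaining assertions follow.
\end{proof}

Let $\ell\ge1$ and let $w\ge0$ be a field on $Q_L^\circ$. We denote by $Z_L^\ell(w)$ the volume of the set of functions $f:Q_L\to\R$ such that $f(0)=0$, the increments of $f$ along lattice edges lie in $[-\ell,\ell]$, and $\Lambda(f,q)+w\ge0$ on $Q_L^\circ$ for some $q:Q_L\to[-2\ell,2\ell]$. This volume is at most $(2\ell)^{L^2-1}$. It is non-decreasing in $w$, and log-concave by the Brunn--Minkowski inequality.

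\begin{lemma}[Cells with free boundary]\label{lem:free}
For $\ell\ge1$, $\varepsilon>0$ and $L\ge L_0(\ell,\varepsilon)$,
$$L^{-2}\log Z_L^\ell(p)\le\sigma(p+\varepsilon)+\varepsilon\qquad\text{for all }p\in[0,\infty)^{14}.$$
\end{lemma}
\begin{proof}
Choose a $C^2$ function $\chi_0:\R\to[0,1]$ which is positive exactly on $(0,1)$, vanishes like a cube at both ends, and satisfies $\int_0^1|\log\chi_0|\le\varepsilon/8$. Set $\chi(i,j)=\chi_0(\frac i{L-1})\chi_0(\frac j{L-1})$. For $(f,q)$ as above, $|f|\le2\ell L$, and the first and second differences of $\chi$ are $O(L^{-1})$ and $O(L^{-2})$. The forms $\Lambda_m$ are combinations of second differences of $f$ and first differences of $q$. The discrete Leibniz rule thus gives
$$\Lambda(\chi f,\chi q)=\chi\,\Lambda(f,q)+O(\ell/L)$$
on $\Z^2$, where the first term is zero outside $Q_L^\circ$ and the constant depends only on $\chi_0$. For large $L$, it follows that $\chi f\in\mathcal Z_L(p+\varepsilon)$. Forgetting the values of $f$ outside $Q_L^\circ$ costs a factor at most $(2\ell)^{4L}$, so that
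$$Z_L^\ell(p)\le(2\ell)^{4L}\,Z_L(p+\varepsilon)\prod_{z\in Q_L^\circ}\chi(z)^{-1}\le\exp(\varepsilon L^2/2)\,Z_L(p+\varepsilon)$$
for large $L$. We conclude by \eqref{eq:uniform}.
\end{proof}

\section{Convergence to the entropy}\label{sec:convergence}

In this section, patterns have level $n$, and their boundary $(\alpha,\beta,\gamma)$ is always divided by $n$, so that it lies in $\mathcal A_1^3$. The corresponding triple of spectral measures is denoted by $\partial g\in\mathcal M^3$. Volumes are taken with respect to the $d_n=n(n+3)/2$ values $g(z)$, $z\ne(0,0)$.

The discretization of a profile $\Phi$ is the pair
\begin{equation}\label{eq:discretization}
g_n(z)=n^2G(z/n)+\tfrac12(-1)^zn\,\tilde G(z/n),\qquad R_n(z)=nF(z/n)+\tfrac12(-1)^z\tilde F(z/n),
\end{equation}
where a constant is subtracted from $g_n$ if we need it to vanish at the origin. Taylor's formula gives the following, with errors $O(1/n)$ controlled by the $C^3$ norm of $\Phi$. At a site $z$ with $(-1)^z=s$, the values $A/n$, $B/n$ and $\Lambda_m$ equal $a_s$, $b_s$ and $p_m^s$ at $z/n$, and the values $M_1/n$, $M_2/n$, $M_3/n$ equal the three expressions in \eqref{eq:values}. In particular, if $\Phi$ is admissible, then $g_n$ is a pattern for large $n$ and $\partial g_n\to\partial\Phi$. By Theorem \ref{thm:density}, the boundary functions of $\Phi$ are then non-increasing, with oscillation at most $1$.

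We will use the reference profile $\Phi_0$ given by
$$G=\frac{u_2-u_1}{10}-\frac{u_1^2+u_2^2}{20},\qquad F=\frac14+\frac{u_1+u_2}{10},\qquad\tilde G=\tilde F=0.$$
The entries of $p_{\Phi_0}$ and the expressions in \eqref{eq:values} are all at least $1/10$. Each boundary vector $\theta$ of its discretization $g_n^0$ satisfies
\begin{equation}\label{eq:spacing}
\frac{j-i}{5n}\le\theta_i-\theta_j\le\frac3{10},\qquad i<j.
\end{equation}

\subsection{Lower bound on the volume}
\begin{proposition}[Patterns around a profile]\label{prop:lower}
Let $\Phi$ be admissible, with discretization $g_n$. There are sets $\mathcal G_n$ of patterns, which differ from $g_n$ by at most $1/8$ on the three sides of $T_n$, such that
$$\liminf_{n\to\infty}n^{-2}\log\Vol\mathcal G_n\ge\int_T\sigma(p_\Phi).$$
\end{proposition}
\begin{proof}
Fix $L$ and $\varepsilon\le1/2$. We apply Lemma \ref{lem:patch} to $O=T_n\setminus\{(0,0)\}$, with the cells $Q_L+v$, $v\in L\Z^2$, which lie in $T_n$ at distance at least $3$ from its sides. We take $w=\Lambda(g_n,R_n)$ where this is defined and $w=1$ elsewhere. For large $n$, the assumptions hold with $w_*=\frac12\min\{1,\min p_\Phi\}$ and $p_v=(1-\varepsilon)p_\Phi(v/n)$.

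The resulting pairs $(f,q)$ satisfy $\Lambda(g_n+f,R_n+q)\ge0$. By Lemma \ref{lem:sigma}, they are bounded independently of $n$, whereas the forms $M_m(g_n,R_n)$ are at least a positive constant times $n$. Hence $g_n+f$ is a pattern for large $n$, and $|f|\le1/8$ on the sides. Since $N_2=O(n^2/L+nL)$, the normalized logarithm of the volume has lower limit at least
$$\int_TL^{-2}\log Z_L((1-\varepsilon)p_\Phi)+\log(1-\varepsilon)-O(L^{-1}|\log(\varepsilon w_*/2)|).$$
Let $L\to\infty$ and then $\varepsilon\to0$, and choose $\mathcal G_n$ by a diagonal argument.
\end{proof}

\subsection{Upper bound on the volume}
For $\bmu\in\mathcal M^3$, let $\mathcal K_n(\bmu,\delta)$ be the set of patterns with $\alpha,\beta\in[0,1)^n$ and $\partial g\in\mathcal B(\bmu,\delta)$.

\begin{proposition}[From patterns to a profile]\label{prop:upper}
For $\bmu\in\mathcal M^3$ and $\delta>0$,
$$\limsup_{n\to\infty}n^{-2}\log\Vol\mathcal K_n(\bmu,\delta)\le S_{2\delta}(\bmu).$$
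\end{proposition}
\begin{proof}
Fix, in this order, $\ell\ge2$, $0<\varepsilon<1/40$, an even $L\ge L_0(\ell,\varepsilon)$ with $L^{-2}\log(2\ell)\le\varepsilon$, and $0<\eta<1/16$. Below, $C$ denotes absolute constants and $o(1)$ refers to $n\to\infty$. We only need to consider those $n$ for which $\mathcal K_n(\bmu,\delta)$ is not empty.

\emph{Step 1: localization.} Attach to each $g\in\mathcal K_n(\bmu,\delta)$ the function $R=\rho+B$ of Lemma \ref{lem:local}. The functions $A$, $B$ and $\rho$ are bounded by $Cn$. For $A$ and $B$, this follows from \eqref{eq:bounded} and, on the diagonal, from $\gamma\in\mathcal A_1$ and $|\gamma|=|\alpha|+|\beta|$. For $\rho$, it follows from $M_2,M_3\ge0$ and $\rho(i,i)=D_1$.

These three functions are monotone on each line of direction $e$. On such a line, the integer parts of $A/\ell$, $B/\ell$ and $\rho/\ell$ therefore form one of at most $\exp(Cn\ell^{-1}\log\ell)$ sequences, for large $n$. Sorting patterns according to all these integer parts, we find a class $\mathcal C$ such that
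\begin{equation}\label{eq:class}
\log\Vol\mathcal K_n(\bmu,\delta)\le\log\Vol\mathcal C+Cn^2\ell^{-1}\log\ell.
\end{equation}
Fix $g_*\in\mathcal C$, with attached function $R_*$, and set $w=\Lambda(g_*,R_*)\ge0$. For $g\in\mathcal C$, the function $f=g-g_*$ has increments in $[-\ell,\ell]$, the function $q=R-R_*$ is bounded by $2\ell$, and $\Lambda(f,q)+w\ge0$.

\emph{Step 2: smoothing.} Let $\lambda=1-8\eta$, $u_0=(2\eta,6\eta)$ and $T^\eta=u_0+\lambda T$. Let $\zeta\ge0$ be a non-zero smooth function supported in $[-\eta,\eta]^2$, and let $\zeta_n$ be its multiple such that $\sum_{v\text{ even}}\zeta_n(v/n)=1$. For a function $f$ on the lattice, $s=\pm$ and $u\in T^\eta$, set
$$f^s(u)=\sum_{(-1)^z=s}\zeta_n(z/n-u)f(z).$$
Define a profile $\bar\Phi$ on $T^\eta$ by
$$G=\frac{g_*^++g_*^-}{2n^2},\qquad\tilde G=\frac{g_*^+-g_*^-}n,\qquad F=\frac{R_*^++R_*^-}{2n},\qquad\tilde F=R_*^+-R_*^-.$$
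Its discretization \eqref{eq:discretization} is exactly the average of the even translates of $(g_*,R_*)$ with weights $\zeta_n(v/n)$. It therefore satisfies all the inequalities of a pattern, and its field $\Lambda$ is $\bar w=\sum_{v\text{ even}}\zeta_n(v/n)w(\cdot+v)$.

The profile $\bar\Phi$ depends on $n$, but it is bounded in $C^3$ uniformly in $n$. This is clear for $G$ and $F$, since $|g_*|\le Cn^2$ and $|R_*|\le Cn$. Pairing $z$ with $z+e_2$ shows that each derivative of $f^+-f^-$ is bounded by a constant, depending on $\zeta$, times
$$n^{-2}\sum_z|f(z+e_2)-f(z)|+n^{-1}\max|f|.$$
This quantity is $O(n)$ for $g_*$. It is $O(1)$ for $R_*$, which is non-decreasing in the direction $e_2$. Consequently, $p:=p_{\bar\Phi}$ is uniformly bounded and Lipschitz, and $\bar w_m(z)=p_m^{(-1)^z}(z/n)+o(1)$. In particular, $p$ and the expressions in \eqref{eq:values} are at least $-o(1)$ on $T^\eta$.

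\emph{Step 3: volume of the class.} For a field $w'\ge0$ on $Q_L^\circ$, set
$$\Psi(w')=L^{-2}\log\big((2\ell)^{L^2-1}/Z_L^\ell(w')\big).$$
This function is non-negative, convex and non-increasing. Let $\mathcal E$ be the set of even $v$ such that $Q_L+v$ lies in the domain of $B$. The cells indexed by a given residue class of $\mathcal E$ modulo $L\Z^2$ are disjoint. Extend spanning trees of these cells to a spanning tree of $T_n$. The increments of $f$ along its $d_n$ edges are unimodular coordinates with values in $[-\ell,\ell]$. By Step 1, those belonging to the cell $Q_L+v$ range over a set of volume at most $Z_L^\ell(w(v+\cdot))$. Averaging the resulting bounds over the $L^2/2$ residue classes gives
$$\log\Vol\mathcal C\le d_n\log(2\ell)-2\sum_{v\in\mathcal E}\Psi(w(v+\cdot)).$$
Let $\mathcal E'$ be the set of even $v$ such that $Q_L+v\subset nT^\eta$. By Jensen's inequality and $\Psi\ge0$, the last sum is at least $\sum_{v\in\mathcal E'}\Psi(\bar w(v+\cdot))$. For large $n$, we have $0\le\bar w(v+\cdot)\le p(v/n)+\varepsilon$ on $Q_L^\circ$, so that Lemma \ref{lem:free} yields
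$$\Psi(\bar w(v+\cdot))\ge\log(2\ell)-\sigma(p(v/n)+2\varepsilon)-2\varepsilon.$$
Since $d_n-2\#\mathcal E'\le C\eta n^2$ and $\sigma$ is uniformly continuous on compact sets,
\begin{equation}\label{eq:classvolume}
n^{-2}\log\Vol\mathcal C\le\int_{T^\eta}\sigma(p+2\varepsilon)+C\eta\log(2\ell)+C\varepsilon+o(1).
\end{equation}

\emph{Step 4: an admissible profile.} Define a profile on $T$ by $\Phi'(u)=(\lambda^{-1}G,\tilde G,F,\lambda\tilde F)(u_0+\lambda u)$. This rescaling preserves the values of $a_s$, $b_s$ and of the expressions in \eqref{eq:values}, and it multiplies $p$ by $\lambda$. For large $n$, the profile $\Phi=(1-20\varepsilon)\Phi'+20\varepsilon\Phi_0$ is admissible and
$$p_\Phi(u)\ge(1-20\varepsilon)\lambda\,\big(p(u_0+\lambda u)+2\varepsilon\big).$$
Using Lemma \ref{lem:sigma}, and in particular $\sigma(p+2\varepsilon)\ge\log(\varepsilon/2)$, we get
\begin{equation}\label{eq:rescale}
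\int_{T^\eta}\sigma(p+2\varepsilon)\le\int_T\sigma(p_\Phi)+C\varepsilon+C\eta|\log\varepsilon|.
\end{equation}

It remains to locate $\partial\Phi$. Iterating $\Lambda_1,\dots,\Lambda_4\ge0$ for $g_*$ gives
\begin{gather*}
D_{i+j}\le A(i,j)\le D_{j-i}\quad(i+j\le n),\qquad D_{2n+i-j}\le B(i,j)\le D_{i+j}\quad(i+j>n),\\
\gamma_j\le\frac{g_*(i,j)-g_*(i-1,j-1)}n\le\gamma_i,
\end{gather*}
and the indices of $D$ have the parity of $i+j$. The sides of $T^\eta$ are within $C\eta$ of those of $T$, and the smoothing has range $\eta$ and preserves parities. Hence, outside a set of $t$ of measure $C\eta$, each boundary function of $\Phi'$ at $t$ lies, up to $o(1)$, between two entries of the corresponding boundary vector of $g_*$ whose indices are within $C\eta n$ of $tn$. These vectors are monotone, and all the functions involved are bounded by $C$. It follows that
$$d(\partial\Phi,\partial g_*)\le C\sqrt\eta+C\varepsilon+o(1).$$
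For small $\varepsilon$ and $\eta$, we thus have $\partial\Phi\in\mathcal B(\bmu,2\delta)$, so that $\int_T\sigma(p_\Phi)\le S_{2\delta}(\bmu)$. We combine \eqref{eq:class}, \eqref{eq:classvolume} and \eqref{eq:rescale}, and let successively $n\to\infty$, $\eta\to0$, $\varepsilon\to0$ and $\ell\to\infty$.
\end{proof}

\subsection{The joint principle for Haar matrices}
For $\bmu=(\mu,\nu,\xi)$, write $\Sigma(\bmu)=\Sigma(\mu)+\Sigma(\nu)+\Sigma(\xi)$, and let $c_*=\frac12\log2\pi-\frac34$.

\begin{theorem}[Three-holed sphere]\label{thm:joint}
The function $S$ is bounded from above. If $X,Y$ are independent Haar matrices in $U_n$, then the law $\prob_n$ of $(\mu_X,\mu_Y,\mu_{XY})$ satisfies a large deviation principle with rate function
$$\mathcal J(\bmu)=-c_*-\tfrac12\Sigma(\bmu)-S(\bmu).$$
\end{theorem}
\begin{proof}
By Weyl's integration formula and Theorem \ref{thm:density}, $\prob_n$ is the image by $g\mapsto\partial g$ of the measure
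\begin{equation}\label{eq:jointlaw}
c_nn^{-d_n}\,\Delta(\alpha)\Delta(\beta)\Delta(\gamma)\,\diff g
\end{equation}
on the patterns with $\alpha,\beta\in[0,1)^n$. For the same reason, $\prob_n$ dominates the image of \eqref{eq:jointlaw} restricted to any set of patterns on which $\alpha$ and $\beta$ are determined by their conjugacy classes. Stirling's formula gives $n^{-2}\log(c_nn^{-d_n})\to c_*$.

\emph{Lower bound.} Let $\Phi$ be admissible, $0<t<1$ and $\Phi_t=(1-t)\Phi+t\Phi_0$. With $\mathcal G_n$ as in Proposition \ref{prop:lower}, consider the set of patterns $(1-t)\mathcal G_n+tg_n^0$. On this set, $|\alpha|$ and $|\beta|$ vary by at most $1/2$. Two distinct points of $\mathcal A_1$ in the same conjugacy class have sums differing by a non-zero integer, so $\alpha$ and $\beta$ are determined by their classes. Moreover, $\partial g\to\partial\Phi_t$ uniformly on this set, and by \eqref{eq:spacing} each boundary vector $\theta$ satisfies
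$$\frac{t(j-i)}{5n}\le\theta_i-\theta_j\le1-\frac{7t}{10},\qquad i<j.$$
The logarithmic singularity is thus uniformly integrable, and $n^{-2}\log(\Delta(\alpha)\Delta(\beta)\Delta(\gamma))$ converges uniformly to $\Sigma(\partial\Phi_t)/2$. For every neighborhood $\mathcal U$ of $\partial\Phi_t$, we obtain
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}n^{-2}\log\prob_n(\mathcal U)\ge c_*+\tfrac12\Sigma(\partial\Phi_t)+\int_T\sigma(p_\Phi)+\tfrac12\log(1-t).
\end{equation}
The spacing bounds show that $\Sigma(\partial\Phi_{1/2})$ is bounded from below independently of $\Phi$. Hence \eqref{eq:lower} bounds $\int_T\sigma(p_\Phi)$, and therefore $S_\delta$ and $S$, from above.

Suppose now that $\mathcal J(\bmu)<\infty$, and choose admissible profiles $\Phi^r$ with $\partial\Phi^r\to\bmu$ and $\int_T\sigma(p_{\Phi^r})\to S(\bmu)$. Adding $(c(u_1+u_2),c',2c,0)$ to a profile changes neither $p_\Phi$ nor \eqref{eq:values}, and it shifts the boundary functions by $c-c'$, $c+c'$ and $2c$. Using integer shifts, we may assume that $\alpha_{\Phi^r}$ and $\beta_{\Phi^r}$ are uniformly bounded. Then so is $\gamma_{\Phi^r}$, whose integral is the sum of theirs. By Helly's theorem, we may assume that the three functions converge pointwise, and their limits represent $\bmu$.

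It follows that $\partial\Phi^r_t$ converges to a triple $\bmu_t$, with $\bmu_t\to\bmu$ as $t\to0$. The spacing bounds and dominated convergence give $\Sigma(\partial\Phi^r_t)\to\Sigma(\bmu_t)$. Since $\log\sin$ is concave on $[0,\pi]$,
$$\Sigma(\bmu_t)\ge(1-t)\Sigma(\bmu)+t\,\Sigma(\partial\Phi_0).$$
Apply \eqref{eq:lower} to $\Phi^r$ and $\mathcal U=\mathcal B(\bmu,\delta)$, and let $r\to\infty$ and then $t\to0$. The lower limit of $n^{-2}\log\prob_n(\mathcal B(\bmu,\delta))$ is at least $-\mathcal J(\bmu)$.

\emph{Upper bound.} For $m>0$, let $\Sigma_m$ be the continuous functional obtained by replacing $\log|z-z'|$ by $\max\{\log|z-z'|,-m\}$ in $\Sigma$. Then $\log(\Delta(\alpha)\Delta(\beta)\Delta(\gamma))\le n^2\Sigma_m(\partial g)/2+3mn/2$. By \eqref{eq:jointlaw} and Proposition \ref{prop:upper},
$$\limsup_{n\to\infty}n^{-2}\log\prob_n(\mathcal B(\bmu,\delta))\le c_*+\tfrac12\sup_{\mathcal B(\bmu,\delta)}\Sigma_m+S_{2\delta}(\bmu).$$
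Letting $\delta\to0$ and then $m\to\infty$, we obtain \eqref{eq:local} with rate function $\mathcal J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:surfaces}}
For spectral measures $a,b$ of matrices $X,Y\in U_n$, let $\prob^{a,b}$ be the law of $\mu_{XVYV^*}$, with $V$ Haar distributed. Given another such pair $a',b'$, we can choose diagonal representatives whose normalized Hilbert--Schmidt distances are $d(a,a')$ and $d(b,b')$. Using the same $V$ for both products, the Hoffman--Wielandt inequality for normal matrices gives
\begin{equation}\label{eq:coupling}
\prob^{a,b}(\mathcal B(\xi,\delta))\le\prob^{a',b'}\big(\mathcal B(\xi,\delta+d(a,a')+d(b,b'))\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $a_n=\mu_{X_n}$ and $b_n=\mu_{Y_n}$. Let $-I^-(\mu,\nu;\xi)$ and $-I^+(\mu,\nu;\xi)$ be the two limits in \eqref{eq:local} for the laws $\prob^{a_n,b_n}$. By \eqref{eq:coupling}, they do not depend on the sequences converging to $\mu$ and $\nu$.

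Consider any random pair $(X,Y)$ in $U_n^2$ and an independent Haar matrix $V$. Let $\mathbb Q_n$ be the law of $(\mu_X,\mu_Y,\mu_{XVYV^*})$, and let $\mathbb Q_n'$ be the law of its first two components. With $\bmu=(\mu,\nu,\xi)$, conditioning on $(X,Y)$ and using \eqref{eq:coupling} gives, for large $n$,
\begin{equation}\label{eq:mixture}
\begin{aligned}
\mathbb Q_n(\mathcal B(\bmu,\delta))&\le\mathbb Q_n'(\mathcal B((\mu,\nu),\delta))\;\prob^{a_n,b_n}(\mathcal B(\xi,5\delta)),\\
\mathbb Q_n(\mathcal B(\bmu,5\delta))&\ge\mathbb Q_n'(\mathcal B((\mu,\nu),\delta))\;\prob^{a_n,b_n}(\mathcal B(\xi,\delta)).
\end{aligned}
\end{equation}
Take for $X,Y$ two independent Haar matrices. Then $\mathbb Q_n=\prob_n$. By the theorem of Hiai and Petz \cite{HP}, the spectral measure of a Haar matrix satisfies a large deviation principle with rate function $-\Sigma$. If $\mu$ and $\nu$ have finite energy, \eqref{eq:mixture} and Theorem \ref{thm:joint} therefore give
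$$I^-(\mu,\nu;\xi)=I^+(\mu,\nu;\xi)=\mathcal J(\mu,\nu,\xi)+\Sigma(\mu)+\Sigma(\nu).$$
This is the principle with rate function \eqref{eq:rate}.

Now let $\mu,\nu$ be arbitrary. Measures of finite energy are dense in $\mathcal M$. For any pair $\mu',\nu'$ of finite energy with $d(\mu,\mu')+d(\nu,\nu')<\delta$, the inequality \eqref{eq:coupling} and the case already proved yield
$$\limsup_{n\to\infty}\frac1{n^2}\log\prob^{a_n,b_n}(\mathcal B(\xi,\delta))\le-\inf_{\mathcal B(\xi,3\delta)}I(\mu',\nu';\cdot)\le\liminf_{n\to\infty}\frac1{n^2}\log\prob^{a_n,b_n}(\mathcal B(\xi,4\delta)).$$
Take the supremum of the middle term over all such pairs and let $\delta\to0$. We find that $I^-=I^+$, and that their common value is the lower limit given in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Suppose that the law of $(\mu_X,\mu_Y)$ satisfies a large deviation principle with rate function $H_0$. By \eqref{eq:mixture} and Theorem \ref{thm:main}, $\mathbb Q_n$ satisfies one with rate function $H_0(\mu,\nu)+I(\mu,\nu;\xi)$. The contraction principle then gives the rate function
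$$\xi\mapsto\inf_{\mu,\nu}\{H_0(\mu,\nu)+I(\mu,\nu;\xi)\}$$
for $\mu_{XVYV^*}$. A commutator corresponds to $X$ Haar distributed and $Y=X^{-1}$, in which case $H_0(\mu,\nu)$ equals $-\Sigma(\mu)$ if $\nu=\bar\mu$ and is infinite otherwise. A factor $V_j''X_{j,n}V_j''^{-1}$ has a deterministic and convergent spectral measure, so its rate function is zero at the limit and infinite elsewhere. Finally, the factors of $W_n$ are independent and invariant by conjugation. The product of two disjoint groups of factors thus corresponds to $H_0(\mu,\nu)=H(\mu)+H'(\nu)$, and the corollary follows by induction on $\mathsf g+\mathsf p$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} S.~Agnihotri and C.~Woodward. Eigenvalues of products of unitary matrices and quantum Schubert calculus. \emph{Math. Res. Lett.} 5, 1998.
\bibitem{BGH} S.~Belinschi, A.~Guionnet and J.~Huang. Large deviation principles via spherical integrals. \emph{Probab. Math. Phys.} 3, 2022.
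\bibitem{Bel} P.~Belkale. Local systems on $\mathbb P^1-S$ for $S$ a finite set. \emph{Compositio Math.} 129, 2001.
\bibitem{BAG} G.~Ben Arous and A.~Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14, 2001.
\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large deviations techniques and applications}. Second edition, Springer, 1998.
\bibitem{Fei} J.~Fei. Three-point conformal blocks in type $A$ via theta bases and Laurent phenomenon algebras. arXiv:2612.05264, 2026.
\bibitem{FGLT} Q.~Fran\c{c}ois, D.~Garc\'ia-Zelada, T.~L\'evy and P.~Tarrago. A positive formula for volumes of moduli spaces of flat unitary connections on compact surfaces. arXiv:2603.20517, 2026.
\bibitem{FT} Q.~Fran\c{c}ois and P.~Tarrago. Positive formula for the product of conjugacy classes on the unitary group. arXiv:2405.06723, 2024.
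\bibitem{HS} A.~Henriques and D.~Speyer. The multidimensional cube recurrence. \emph{Adv. Math.} 223, 2010.
\bibitem{HP} F.~Hiai and D.~Petz. A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36, 2000.
\bibitem{Jek} D.~Jekel. Free information geometry and the model theory of noncommutative stochastic processes. arXiv:2604.12212, 2026.
\bibitem{Kac} V.~Kac. \emph{Infinite dimensional Lie algebras}. Third edition, Cambridge University Press, 1990.
\bibitem{Knu} D.~Knuth. Overlapping Pfaffians. \emph{Electron. J. Combin.} 3(2), 1996.
\bibitem{KT} A.~Knutson and T.~Tao. The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture. \emph{J. Amer. Math. Soc.} 12, 1999.
\bibitem{KTW} A.~Knutson, T.~Tao and C.~Woodward. A positive proof of the Littlewood--Richardson rule using the octahedron recurrence. \emph{Electron. J. Combin.} 11, 2004.
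\bibitem{NS} H.~Narayanan and S.~Sheffield. Large deviations for random hives and the spectrum of the sum of two random matrices. \emph{Ann. Probab.} 52, 2024.
\bibitem{Rie} K.~Rietsch. Quantum cohomology rings of Grassmannians and total positivity. \emph{Duke Math. J.} 110, 2001.
\bibitem{Spe} D.~Speyer. $L$-log-concavity and a proof of the conjecture of Lam, Postnikov and Pylyavskyy. Preprint, 2026.
\bibitem{Voi} D.~Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104, 1991.
\bibitem{Wit} E.~Witten. On quantum gauge theories in two dimensions. \emph{Comm. Math. Phys.} 141, 1991.
\end{thebibliography}

\end{document}
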